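\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{hyp}{Assumption}
\numberwithin{equation}{section}

\newcommand{\dx}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Convergence of the Nadaraya--Watson particle approximation for calibrated local stochastic volatility models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the particle method used to calibrate local stochastic volatility models. As for the Adaptive Biasing Force process, a conditional expectation given one coordinate is replaced by a Nadaraya--Watson estimator. Here it enters the diffusion coefficient, so that the nonlinearity has the same order as the smoothing effect of the noise.

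We prove that the particle system converges to the calibrated model, pathwise and at a polynomial rate in the number $N$ of particles, on every bounded time interval. The variance factor is any It\^o process with bounded characteristics and with values in a compact subset of $(0,\infty)$. Neither its range nor its correlation with the asset is restricted. All bandwidths $N^{-b}$ with $0<b<1/3$ are allowed, including the usual choice $N^{-1/5}$. The initial log-price is assumed to have a positive log-Lipschitz density, and the particles follow the local volatility in a region of vanishing probability.
\end{abstract}

\section*{Introduction}

Several algorithms force one coordinate of a diffusion to have prescribed time marginals, and the correction which achieves this is a conditional expectation. In the Adaptive Biasing Force method the correction is additive. The force acting on the reaction coordinate is compensated by its conditional mean, and the law of that coordinate then follows the heat equation. Jourdain, Leli\`evre and Roux \cite{JLR} replaced this conditional mean by a Nadaraya--Watson estimator built on $N$ particles. They obtained an error of order $\alpha+\sqrt\varepsilon+N^{-1/2}e^{K/(\alpha\varepsilon^2)}$, where $\varepsilon$ is the bandwidth and $\alpha$ regularizes the denominator.

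The same approximation has since become the standard tool for a problem in which the correction is multiplicative. Given a positive function $\Sigma$ and a positive process $Y$, consider
\begin{equation}\label{eq:LSV}
\dx X_t=-a_t\,\dx t+\sqrt{2a_t}\,\dx W_t,\qquad a_t=\Sigma(t,X_t)\frac{Y_t}{\E[Y_t|X_t]}.
\end{equation}
By Gy\"ongy's argument \cite{Gy}, $X$ has the time marginals of the diffusion
\begin{equation}\label{eq:LV}
\dx \tilde X_t=-\Sigma(t,\tilde X_t)\,\dx t+\sqrt{2\Sigma(t,\tilde X_t)}\,\dx W_t,\qquad \tilde X_0=X_0.
\end{equation}
If $\sqrt{2\Sigma}$ is the Dupire local volatility, $e^{X}$ is thus a price with stochastic variance factor $Y$ which reproduces all European option prices. Guyon and Henry-Labord\`ere \cite{GHL} proposed to simulate \eqref{eq:LSV} with Nadaraya--Watson particles, and their method is widely used. Whether it converges is a basic question on equations with conditional expectations.

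Two difficulties arise. First, the Lipschitz constant of the estimator blows up as $\varepsilon\to0$, and a direct use of Gr\"onwall's lemma gives an exponential factor as above. For a drift, the noise gains a derivative which can compensate for this. For \eqref{eq:LSV} nothing is gained, even in short time: an oscillation of the estimator creates an oscillation of the same order in the conditional expectation. Second, any stability estimate requires some regularity of the limit.

To our knowledge, published results avoid these difficulties by a restriction on $Y$ or by keeping the regularization fixed. Existence is proved in \cite{AT} for short times and nearly constant factors, in \cite{JZ} for finitely many regimes satisfying a condition on their values, and in \cite{LSZ} in a stationary setting. The closest results to ours are those of Djete \cite{Dj} and Mustapha \cite{Mu}, who obtain existence and propagation of chaos, respectively for restricted volatility parameters and for a finite-valued factor with small range. Regularized equations are studied in \cite{BBBS,RT}, the weak error on the marginals of a discretized scheme in \cite{FJWZ}, and iterative methods in \cite{BBHS}. Arnese \cite{Ar} proves logarithmic rates for conditional expectations in the drift, and notes that \eqref{eq:LSV} is out of reach of his method.

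In this paper we prove convergence at a polynomial rate, for an arbitrary horizon and without any smallness assumption (Theorem~\ref{th:main} below). The proof rests on two facts. At high frequencies, the linearized feedback of the estimator on itself has gain at most $1-\inf Y/\sup Y$, whatever the kernel. Moreover, with frozen coefficients, each Stieltjes transform of the conditional law of $Y$ solves a \emph{scalar} linear equation. The second fact gives a Liouville theorem, and hence the regularity of the limit which is needed to use the first.

Section~\ref{sec:results} states the results. Section~\ref{sec:linear} contains estimates for the equation with given coefficients and for the linearized equation. The Liouville theorem is proved in Section~\ref{sec:liouville}. In Section~\ref{sec:reg} we construct the limit process from a regularized dynamics and study its stability. Section~\ref{sec:particles} deals with the particle system.

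\section*{Notation}

We fix $T>0$ and $I=[y_-,y_+]$, with $0<y_-<1<y_+$. We denote by $\HH$ the dual of the Sobolev space $H^3(I)$, by $|\cdot|$ its norm and by $\la\cdot,\cdot\ra$ the duality. It is a Hilbert space, on which smooth functions of $y\in I$ act by multiplication. The norm of a nonnegative measure is comparable to its mass, and sets of measures of bounded mass are relatively compact. The map $y\mapsto\delta_y\in\HH$ is of class $C^2$, with derivatives $\delta_y'$ and $\delta_y''$.

For $P=(t,x)$ and $P'=(t',x')$ we set $d(P,P')=\max(|t-t'|^{1/2},|x-x'|)$. H\"older continuity always refers to $d$ and is meant uniformly. We write $Q_r(P)=(t-r^2,t]\times(x-r,x+r)$. A \emph{kernel of range $\varepsilon\geq0$} is a probability measure $\Psi$ on $[0,2\varepsilon^2]\times[-\varepsilon,\varepsilon]$, acting by convolution in $(t,x)$.

A \emph{weight} is a positive function $w$ on $\R$ such that $\log w$ is Lipschitz. For an exponent $q\geq2$, which will be clear from the context, we set
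$$\|f\|_w^q=\int_\R|f|^qw^{1-q}\,\dx x,\qquad \|f\|_{w,t}^q=\int_0^t\|f(s,\cdot)\|_w^q\,\dx s.$$
Constants $K$ may change from line to line. They never depend on $N$, on the bandwidth $\varepsilon$, or on the threshold $\theta$ introduced below.

The next lemma converts a distance between trajectories into a weak norm.

\begin{lem}\label{lem:weak}
Let $X,X'$ be real random variables with densities bounded by $Kw$. There is a function $D\geq0$ with $\|D\|_w^q\leq K\E|X'-X|^q$ such that, for every $\HH$-valued random variable $\xi$ with $|\xi|\leq1$,
$$\E[\xi(\delta_{X'}-\delta_X)]=\partial_xU_1+U_0,\qquad |U_0|+|U_1|\leq D.$$
\end{lem}
\begin{proof}
On the event $\{|X'-X|\leq1\}$, write $\delta_{X'}-\delta_X=\partial_x(\mathbf 1_{x\geq X'}-\mathbf 1_{x\geq X})$. Then $|U_1|\leq D_1$, where $D_1(x)$ is the probability that this event occurs and that $x$ lies between $X$ and $X'$. For $g\geq0$ we have $\int D_1g\leq2\E[|X'-X|\,\mathcal Mg(X)]$, where $\mathcal M$ is the maximal operator over radii at most $1$. Since $\mathcal M$ is bounded on $\LL^{q/(q-1)}(w\,\dx x)$, duality gives the bound on $D_1$. On the complementary event, $|U_0|$ is at most the sum $D_0$ of the two corresponding sub-probability densities. We have $D_0\leq Kw$ and $\int D_0\leq2\E|X'-X|^q$. Take $D=D_0+D_1$.
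\end{proof}

\section{Assumptions and main results}\label{sec:results}

We work on a filtered probability space carrying a Brownian motion $(W,B)$, where $W$ is real and $B$ is finite-dimensional.

\begin{hyp}\label{hyp:S}
The function $\Sigma$ is smooth on $[0,T]\times\R$, bounded together with its derivatives, and bounded from below by a positive constant.
\end{hyp}

\begin{hyp}\label{hyp:Y}
The process $Y$ takes its values in $I$, and $\dx Y_t=b_t\,\dx t+\sigma_t\,\dx W_t+\tilde\sigma_t\cdot\dx B_t$ for some bounded progressively measurable processes $b,\sigma,\tilde\sigma$.
\end{hyp}

No Markov property or ellipticity is required of $Y$, and the correlation with $W$ may be equal to $\pm1$.

\begin{hyp}\label{hyp:0}
The variable $X_0$ is $\mathcal F_0$-measurable, integrable and independent of $Y_0$. It has a positive density $\rho_0$, and the derivatives of $\log\rho_0$ of each order $k\geq1$ are bounded.
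\end{hyp}

A logistic law of any width is an example. Assumption~\ref{hyp:0} implies
\begin{equation}\label{eq:tail}
(1+|x|)\rho_0(x)\leq K,\qquad \int_{\{\rho_0\leq\theta\}}\rho_0\leq K\sqrt\theta .
\end{equation}

The conditional expectation cannot be estimated where there are no particles, and every implementation needs a rule for the tails. We switch off the stochastic factor there. For a threshold $\theta\in(0,1]$ let $\chi_\theta=\min(1,(\rho_0/\theta-1)^+)$, let $\chi_0\equiv1$, and set
$$v(x,y)=1+\chi_\theta(x)(y-1)\in I.$$
The functions $\chi_\theta$ are Lipschitz uniformly in $\theta$. We call \emph{leverage function} any measurable $\ell(t,x)$ with values in $[\inf\Sigma/y_+,\sup\Sigma/y_-]$. We associate with it $a(t,x,y)=\ell(t,x)v(x,y)$ and the equation
\begin{equation}\label{eq:SDE}
\dx X_t=-a(t,X_t,Y_t)\,\dx t+\sqrt{2a(t,X_t,Y_t)}\,\dx W_t .
\end{equation}

\begin{defi}
A regular solution with threshold $\theta\in[0,1]$ is a pair $(X,\ell)$ such that $\ell$ is a H\"older continuous leverage function, $X$ is an adapted solution of \eqref{eq:SDE} started from $X_0$, and $\ell(t,X_t)\E[v(X_t,Y_t)|X_t]=\Sigma(t,X_t)$ for all $t\leq T$.
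\end{defi}

For $\theta=0$ this is Equation \eqref{eq:LSV}. We turn to the particle system.

\begin{hyp}\label{hyp:N}
The triples $(X_0^n,Y^n,W^n)$, $1\leq n\leq N$, are independent copies of $(X_0,Y,W)$ on the product filtered space. The function $\psi$ is a smooth probability density supported in $[-1,1]$, with $\psi(0)>0$.
\end{hyp}

With $\psi_\varepsilon=\varepsilon^{-1}\psi(\cdot/\varepsilon)$, define
\begin{equation}\label{eq:NW}
\hat Y^N(t,x)=\frac{\sum_{n}\psi_\varepsilon(x-X_t^n)Y_t^n}{\sum_{n}\psi_\varepsilon(x-X_t^n)},\qquad
\ell^N(t,x)=\frac{\Sigma(t,x)}{v(x,\hat Y^N(t,x))},
\end{equation}
where $\hat Y^N=1$ if the denominator vanishes. The particle $X^n$ solves \eqref{eq:SDE} with $(\ell^N,X_0^n,Y^n,W^n)$ in place of $(\ell,X_0,Y,W)$. Where $\rho_0\geq2\theta$, this is exactly the dynamics of \cite{GHL}. At a particle position the denominator is at least $\psi_\varepsilon(0)$. The system therefore has Lipschitz coefficients and a unique strong solution.

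Assumptions \ref{hyp:S} to \ref{hyp:N} are in force throughout. The first statement describes the limit.

\begin{theo}[The limit process]\label{th:limit}
For each $\theta\in[0,1]$ there is a unique regular solution $(X^\theta,\ell^\theta)$, and $X^\theta$ has the time marginals of \eqref{eq:LV}. Moreover,
$$\E\sup_{t\leq T}|X^\theta_t-X^0_t|^2+\int_0^T\!\!\int_\R|\ell^\theta-\ell^0|^2\rho_0\leq K\sqrt\theta .$$
\end{theo}

Let $X^{\theta,n}$ be the copy of $X^\theta$ driven by $(X^n_0,Y^n,W^n)$. These processes are independent. Our main result is the following.

\begin{theo}[Convergence of the particle method]\label{th:main}
Let $\gamma>0$ and $\nu\in(0,1)$. There is a constant $K$ such that, for all $N$ and all $\varepsilon,\theta\in(0,1]$ satisfying
$$\delta:=\varepsilon+(N\varepsilon^3\theta)^{-1/5}\leq N^{-\gamma},$$
and for all $n\leq N$,
\begin{equation}\label{eq:main1}
\E\sup_{t\leq T,\,x\in\R}|\ell^N-\ell^\theta|^2+\E\sup_{t\leq T}|X^n_t-X^{\theta,n}_t|^2\leq K\delta^{2\nu}.
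\end{equation}
Consequently,
\begin{equation}\label{eq:main2}
\E\int_0^T\!\!\int_\R|\ell^N-\ell^0|^2\rho_0+\E\sup_{t\leq T}|X^n_t-X^{0,n}_t|^2\leq K\big(\delta^{2\nu}+\sqrt\theta\big).
\end{equation}
\end{theo}

The threshold causes no calibration error. By \eqref{eq:main1}, the law of $X^n_t$ is within $K\delta^\nu$ of that of $\tilde X_t$ in quadratic Wasserstein distance. Theorem~\ref{th:limit} follows from Propositions \ref{prop:exist} and \ref{prop:stab}, and Theorem~\ref{th:main} is proved in Section~\ref{sec:particles}.

\section{Densities and linear estimates}\label{sec:linear}

In this section we first consider \eqref{eq:SDE} for a given leverage function. We then study the linearization of the nonlinear equation.

\subsection{Existence of a continuous density}

\begin{lem}\label{lem:density}
Let $\ell$ be a H\"older continuous leverage function and let $X$ solve \eqref{eq:SDE}. The law of $(X_t,Y_t)$ has the form $\dx x\,p(t,x)(\dx y)$, where $p/\rho_0:[0,T]\times\R\to\HH$ is bounded and uniformly continuous.
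\end{lem}
\begin{proof}
Let $g_s(x)=(4\pi s)^{-1/2}e^{-x^2/4s}$ and, for $s\leq t$ and $\eta\in(0,1]$,
$$p^{s,\eta}(t,x)=\E\big[g_{a(t,x,Y_s)(t-s+\eta^2)}(X_s-x)\,\delta_{Y_s}\big].$$
Apply It\^o's formula in the variable $s$. The time derivative cancels the second derivative in space, up to the factor $a(s,X_s,Y_s)-a(t,x,Y_s)$. The other terms contain at most one derivative in space, and derivatives in $y$ do not change the Gaussian bounds. If $\beta\leq1$ is the H\"older exponent of $\ell$, we get
\begin{equation}\label{eq:param}
|\partial_sp^{s,\eta}(t,x)|\leq K(t-s)^{\beta/2-1}\,\E\, g_{K(t-s+\eta^2)}(X_s-x).
\end{equation}
Let $m(s)=\sup_x\PP(|X_s-x|\leq\eta)/(\eta\rho_0(x))$. Since $X_s-X_0$ is conditionally sub-Gaussian and $\log\rho_0$ is Lipschitz, $m\leq K/\eta$. The expectation in \eqref{eq:param} is at most $Km(s)\rho_0(x)$, and $|p^{0,\eta}|\leq K\rho_0$. Hence $m(t)\leq K+K\int_0^t(t-s)^{\beta/2-1}m(s)\dx s$, so that $m\leq K$ uniformly in $\eta$. It follows that
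$$|p^{t,\eta}(t,x)-p^{s,\eta}(t,x)|\leq K(t-s)^{\beta/2}\rho_0(x).$$
For $s<t$, $p^{s,\eta}$ converges to $p^{s,0}$ as $\eta\to0$. Thus $p^{t,\eta}(t,x)$ converges to a limit $p(t,x)$, which is the required density, and $|p-p^{s,0}|\leq K(t-s)^{\beta/2}\rho_0$. For each $h>0$ the functions $p^{s,0}/\rho_0$ are uniformly equicontinuous on $\{t\geq s+h\}$. Finally, $p^{0,0}/\rho_0$ tends uniformly to the law of $Y_0$ as $t\to0$. This proves the uniform continuity.
\end{proof}

We write $\rho=\la p,1\ra$. By It\^o's formula,
\begin{equation}\label{eq:FP}
\partial_tp=\partial_{xx}(ap)+\partial_xG+H,\qquad G=\E[\xi_t(X_t)\delta_{X_t}],\quad H=\E[h_t\delta_{X_t}],
\end{equation}
where
$$\xi_t(x)=a(t,x,Y_t)\delta_{Y_t}-\sqrt{2a(t,x,Y_t)}\,\sigma_t\delta'_{Y_t},\qquad h_t=b_t\delta'_{Y_t}+\tfrac12(\sigma_t^2+|\tilde\sigma_t|^2)\delta''_{Y_t}$$
are bounded in $\HH$. In particular $|G|+|H|\leq K\rho$. We extend $p$ and $\Sigma$ to negative times by their values at $t=0$.

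\subsection{Stability of the trajectories}

We use maximal functions to handle Sobolev coefficients, as in \cite{CDL}. Given $\ell$, let
$$c(t,x)=1+\sup_{0<|h|\leq1}|\ell(t,x+h)-\ell(t,x)|/|h|,$$
so that $|a(t,x',y)-a(t,x,y)|\leq Kc(t,x)|x'-x|$ for all $x,x',y$.

\begin{lem}\label{lem:path}
Let $q\geq2$. Assume that $\partial_x\ell$ has norm at most $C$ in $\LL^{4q}((0,T)\times(j,j+1))$ for every $j$, and let $X$ solve \eqref{eq:SDE}. Let $X'$ solve \eqref{eq:SDE} with the same $(X_0,Y,W)$ and with another coefficient $a'$, associated with a possibly random leverage function. For a stopping time $\tau\leq T$, set $\Delta=X'-X$ and
$$\NN(t)=\E\int_0^{t\wedge\tau}c(s,X_s)^q|\Delta_s|^q\,\dx s.$$
If $\E\int_0^{t\wedge\tau}|a'-a|^q(s,X_s',Y_s)\dx s\leq C(\mathcal E+\NN(t))$ for all $t\leq T$, then
$$\NN(T)+\E\sup_{t\leq\tau}|\Delta_t|^q\leq K\mathcal E .$$
\end{lem}
\begin{proof}
Let $Z_t=\sup_{s\leq t\wedge\tau}|\Delta_s|^q$. The Burkholder--Davis--Gundy inequality gives $\E Z_t\leq K(\mathcal E+\NN(t))$.

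We use Krylov's estimate \cite[Chapter 2]{Kr}. For a real It\^o process with bounded drift, and with diffusion coefficient bounded above and below, it states that $\E[\int_S^T|f|(s,X_s)\dx s\,|\,\mathcal F_S]\leq K\|f\|_{\LL^2}$ for every stopping time $S\leq T$. By the maximal inequality, $c^q$ is bounded in $\LL^4((0,T)\times(j,j+1))$. We apply Krylov's estimate from the hitting time of each interval $[j,j+1]$. The conditional expectation of the number of intervals visited is bounded. Hence $A_t=\int_0^tc(s,X_s)^q\dx s$ satisfies $\E[A_t-A_S|\mathcal F_S]\leq K(t-s)^{1/4}$ whenever $s\leq S\leq t$. Integrating by parts,
$$\NN(t)-\NN(s)\leq\E\Big[Z_s(A_t-A_s)+\int_s^t(A_t-A_r)\dx Z_r\Big]\leq K(t-s)^{1/4}\,\E Z_t .$$
For $t-s$ below a fixed constant this gives $\NN(t)\leq2\NN(s)+\mathcal E$. We conclude by iteration.
\end{proof}

We shall also use the identity
\begin{equation}\label{eq:split}
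\xi'(X')\delta_{X'}-\xi(X)\delta_X=(\xi'-\xi)(X')\delta_{X'}+\xi(X')(\delta_{X'}-\delta_X)+(\xi(X')-\xi(X))\delta_X,
\end{equation}
where $\xi'$ is defined from $a'$. Here $|\xi'-\xi|\leq K|a'-a|$ and $|\xi(X')-\xi(X)|\leq Kc(t,X)|\Delta|$.

\subsection{The linearized equation}

For a kernel $\Psi$ and an $\HH$-valued function $\mu$, set
$$\Theta[\mu]=\Sigma\,\frac{\la\Psi*\mu,1\ra}{\la\Psi*\mu,v(x,\cdot)\ra},\qquad\Phi[\mu]=\Theta[\mu]\,v\mu,$$
with $\Theta=\Sigma$ where $\chi_\theta=0$. If $\Psi$ is the Dirac mass, the calibration condition reads $\ell=\Theta[p]$.

Freeze $\Sigma$ and $v$ at a point $(t_0,x_0)$, and let $\pi$ be a probability measure on $I$. Put $\lambda=v(x_0,\cdot)/\la\pi,v(x_0,\cdot)\ra$ and $a_0=\Sigma(t_0,x_0)\lambda$. The differential of $\Phi$ at the constant $\pi$ is
$$\mathcal Lu=a_0u+a_0\pi\,\la\Psi*u,1-\lambda\ra .$$
The next lemma is the reason why no smallness is needed.

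\begin{lem}\label{lem:frozen}
Let $q\geq2$. Let $u,g_0,g_1,g_2\in\LL^q((-\infty,t_0)\times\R;\HH)$ have bounded supports and vanish for $t<t_0-4r^2$. If $\partial_tu-\partial_{xx}\mathcal Lu=\partial_{xx}g_2+\partial_xg_1+g_0$, then
$$\|u\|_{\LL^q}\leq K\big(\|g_2\|_{\LL^q}+r\|g_1\|_{\LL^q}+r^2\|g_0\|_{\LL^q}\big),$$
where $K$ does not depend on $r,\pi,\Psi$ or $(t_0,x_0)$.
\end{lem}
\begin{proof}
The operator $\mathcal R=(\partial_t-a_0\partial_{xx})^{-1}\partial_{xx}$ has symbol $-k^2/(ik_0+a_0k^2)$. It is bounded on $\LL^q(\R^2;\HH)$. Indeed, Cauchy's formula, on a contour of the right half-plane surrounding the range of $a_0$, reduces this to scalar multipliers. To these we apply the Marcinkiewicz theorem \cite[Chapter IV]{St}: the $\LL^q$ norm of a multiplier $m$ is bounded by $K\max_{i,j\leq1}\sup|k_0^ik^j\partial_{k_0}^i\partial_k^jm|$, also on Hilbert-valued functions. Together with Young's inequality, this shows that
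$$u^0=(\partial_t-a_0\partial_{xx})^{-1}(\partial_{xx}g_2+\partial_xg_1+g_0)$$
satisfies the announced bound.

We have $u=u^0+\mathcal R(a_0\pi e)$, with $e=\Psi*\la u,1-\lambda\ra$. Hence $e=\Psi*\la u^0,1-\lambda\ra+\Psi*\mathcal Te$, where $\mathcal T$ is the scalar multiplier with symbol
$$m=\Big\la\pi,(\lambda-1)\frac{a_0k^2}{ik_0+a_0k^2}\Big\ra=\frac12\Big\la\pi,(\lambda-1)\frac{a_0k^2-ik_0}{a_0k^2+ik_0}\Big\ra .$$
The second equality uses $\la\pi,\lambda\ra=1$. The last fraction has modulus one, so that
\begin{equation}\label{eq:gain}
|m|\leq\tfrac12\la\pi,|\lambda-1|\ra=\la\pi,(1-\lambda)^+\ra\leq\varrho:=1-y_-/y_+<1 .
\end{equation}
The functions $k_0\partial_{k_0}m$, $k\partial_km$ and $k_0k\partial_{k_0}\partial_km$ are bounded. By the Marcinkiewicz theorem, $\|\mathcal T^j\|_{\LL^q\to\LL^q}\leq Kj^2\varrho^j$ for $j\geq1$. Convolution by $\Psi$ is a contraction which commutes with $\mathcal T$, and all these operators only involve the past. The Neumann series therefore gives $\|e\|_{\LL^q}\leq K\|u^0\|_{\LL^q}$, and the lemma follows.
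\end{proof}

We now localize this estimate. In the next lemma all cylinders have the same top $P_0$, and $\|\cdot\|_Q$ is the norm of $\LL^q(Q)$.

\begin{lem}\label{lem:local}
Let $q\geq2$. There are $\omega_0>0$ and $K$ with the following property. Let $r\leq\omega\leq\omega_0$, and let $\Psi$ have range at most $\omega r$. Let $\mu,\mu'$ be bounded and $\HH$-valued on $Q_{3r}$. Assume that either $\chi_\theta=0$ on $Q_{3r}$, or $|\mu-\pi|+|\mu'-\pi|\leq\omega\pi(I)$ on $Q_{3r}$ for some positive measure $\pi$. If $u=\mu'-\mu$ satisfies $u=\partial_xU_1+U_0$ in $Q_{3r}$, and
$$\partial_tu=\partial_{xx}(\Phi[\mu']-\Phi[\mu]+f_2)+\partial_xf_1+f_0\quad\text{in }Q_{2r},$$
then
$$\|u\|_{Q_r}\leq K\omega\|u\|_{Q_{3r}}+K\big\||f_2|+r|f_1|+r^2|f_0|\big\|_{Q_{2r}}+K\big\|r^{-1}|U_1|+|U_0|\big\|_{Q_{3r}}.$$
\end{lem}
\begin{proof}
By homogeneity we may take $\pi(I)=1$. If $\chi_\theta=0$ on $Q_{3r}$, then $\Phi[\mu]=\Sigma\mu$ and any $\pi$ will do. By Taylor's formula, $\Phi[\mu']-\Phi[\mu]=\mathcal Lu+f$ with $\|f\|_{Q_{2r}}\leq K\omega\|u\|_{Q_{3r}}$. Let $\zeta$ be a cutoff equal to $1$ on $Q_r$ and to $0$ outside $Q_{2r}$, with derivatives of the natural size. With $F=\mathcal Lu+f+f_2$,
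\begin{align*}
(\partial_t-\partial_{xx}\mathcal L)(\zeta u)={}&\partial_{xx}\big(\zeta(f+f_2)+[\zeta,\mathcal L]u\big)-2\partial_x(F\partial_x\zeta)+F\partial_{xx}\zeta\\
&+u\,\partial_t\zeta+\zeta(\partial_xf_1+f_0).
\end{align*}
By the assumption on the range, the commutator has norm at most $K\omega\|u\|_{Q_{3r}}$. In the other terms containing $u$, substitute $u=\partial_xU_1+U_0$ and $\mathcal Lu=\partial_x\mathcal LU_1+\mathcal LU_0$. Then move the derivative of $U_1$, and that of $f_1$, outside by Leibniz's rule. Lemma~\ref{lem:frozen} gives the result.
\end{proof}

\section{A Liouville theorem}\label{sec:liouville}

Lemma~\ref{lem:local} only applies where the oscillation is small. The following result will show that large oscillations cannot occur at small scales.

\begin{theo}\label{th:liouville}
Let $\mu$ be a continuous function from $(-\infty,0]\times\R$ to the probability measures on $I$. Let $\ell$ be H\"older continuous, and assume that $\ell\la\mu,y\ra$ is a positive constant. If $\partial_t\mu=\partial_{xx}(\ell y\mu)$, then $\mu$ is constant.
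\end{theo}

For $z\in\mathbb C\setminus I$, set $S_z=\la\mu,y/(y-z)\ra$. Since $y^2/(y-z)=y+zy/(y-z)$ and $\ell\la\mu,y\ra$ is constant,
\begin{equation}\label{eq:Sz}
\partial_tS_z=\partial_{xx}(z\ell S_z).
\end{equation}
The same algebra produces the Riemann invariants of multicomponent chromatography \cite{RAA}. We show that, for $z$ close to the real axis, $S_z$ is almost proportional to a positive function. The argument follows a dominant direction under complex perturbation, in the spirit of \cite{Ru}.

\subsection{Ratios of solutions}

Let $a$ be H\"older continuous and bounded between two positive constants. In this subsection, \emph{solution} means locally square integrable solution of $\partial_tS=\partial_{xx}(aS)$, and constants depend only on the two bounds on $a$. Cylinders have their top at the origin. We denote by $[f]_R$ the average of $f$ on $Q_R$, and set $\|f\|_R=[|f|^2]_R^{1/2}$.

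By classical parabolic theory, solutions are continuous and Green functions exist. We use three further standard facts.
\begin{itemize}
\item[(a)] If $g\geq0$ solves $\partial_tg+a\partial_{xx}g=0$ in $(-2,2)^2$, then $\sup_{[1/2,1]\times[-1,1]}(g+|\partial_xg|)\leq K\inf_{[-1,0]\times[-1,1]}g$. This combines the Harnack inequality \cite{KS} with the interior gradient estimate in one space dimension \cite[Chapter XI]{Li}.
\item[(b)] The diffusion with generator $a\partial_{xx}$ has sub-Gaussian increments. Started in $[-j,j]$, it lies in $[-1,1]$ after any given time in $[1/2,3]$ with probability at least $c_j>0$.
\item[(c)] On $(-16,0)\times\R$, the equation $\partial_tu=\partial_{xx}(au+f)$ with zero initial value has a unique solution in $\LL^2(e^{-|x|}\dx x\dx t)$, and $\|u\|\leq K\|f\|$ in this space. This is the energy estimate for the primitive $F$ of $u$, which solves $\partial_tF=\partial_x(a\partial_xF+f)$.
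\end{itemize}

For a positive function $V$, let $m(R)=\int_{-R}^RV(-R^2,x)\dx x$. We say that $V$ is \emph{doubling} if $[V]_R$, $[V]_{2R}$ and $m(R)/R$ are comparable for all $R>0$, with constants as above. For $r>0$, let $V^r$ be the solution on $\{t>-16r^2\}$ with initial value $1$, extended by $1$ to earlier times. It is positive and bounded. The next two lemmas belong to the theory of normalized adjoint solutions \cite{Ba,Es}, and the choice of scale in the first one comes from \cite{FS}. We include the proofs.

\begin{lem}\label{lem:doubling}
The functions $V^r$ are doubling, uniformly in $r$.
\end{lem}
\begin{proof}
Replace $a$ by a constant before time $-16r^2$. The measures $V^r(t,x)\dx x$ are then transported by the diffusion at all times. By (b), $m(2R)\leq2^nm(R)$ for some fixed $n\geq2$, and $[V^r]_R\geq m(R)/(KR)$. It remains to prove that $\hat m\leq Km$, where
$$\hat m(R)=\sup_{-R^2\leq t\leq0}\int_{-R}^RV^r(t,x)\dx x .$$
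Given $R_0$, choose $R$ among the numbers $2^kR_0$, $k\geq0$, so as to maximize $R^{-n}\hat m(R)$. This is possible since $V^r$ is bounded. Let $j\geq2$ be a power of two. Decomposing according to the position at time $-2R^2$, we get from (b)
$$\hat m(R)\leq\int_{-jR}^{jR}V^r(-2R^2,x)\dx x+K\sum_{k\geq0}e^{-4^kj^2/K}\hat m(2^{k+1}jR).$$
By maximality, the last term is at most $\hat m(R)/2$ for a large fixed $j$. The integral is at most $m(R)/c_j$. Thus $\hat m(R_0)\leq(R_0/R)^n\hat m(R)\leq K(R_0/R)^nm(R)\leq Km(R_0)$.
\end{proof}

\begin{lem}\label{lem:ratio}
There is $\alpha>0$ such that, if $V$ is doubling, if $V$ and $S$ are solutions in $Q_{4R}$, and if $\kappa\leq1$, then
\begin{equation}\label{eq:ratio}
\sup_{Q_R}\Big|\frac SV\Big|\leq K\frac{[|S|]_{2R}}{[V]_R},\qquad \operatorname*{osc}_{Q_{\kappa R}}\frac SV\leq K\kappa^\alpha\sup_{Q_R}\Big|\frac SV\Big|,\qquad\|V\|_R\leq K[V]_R .
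\end{equation}
If $S$ is also doubling, then $S/V=c\,(1+O(\kappa^\alpha))$ on $Q_{\kappa R}$ for some constant $c>0$.
\end{lem}
\begin{proof}
Take $R=1$ and $P\in Q_1$. Let $g$ be the Dirichlet Green function of $\partial_t+a\partial_{xx}$ in $\{|x|<7/2\}$ with pole $P$, extended by zero to later times. Put $\Gamma(P)=\min_{|x|\leq3}g(-9,x)$. For a nonnegative solution $S$, the maximum principle gives
\begin{equation}\label{eq:low}
S(P)\geq\Gamma(P)\int_{-3}^3S(-9,x)\dx x .
\end{equation}
Let $\zeta$ be a cutoff equal to $1$ on $Q_{3/2}$ and to $0$ outside $Q_2$. For any solution $S$,
$$S(P)=\iint S\,\big(g\,(\partial_t\zeta+a\partial_{xx}\zeta)+2a\,\partial_x\zeta\,\partial_xg\big).$$
Applying (a) along a chain which avoids the pole, we have $g+|\partial_xg|\leq K\Gamma(P)$ on $Q_2\setminus Q_{3/2}$. Hence $|S(P)|\leq K\Gamma(P)[|S|]_2$. In particular, $V(P)$ is comparable to $\Gamma(P)[V]_1$. This proves the first inequality. It also shows that the ratio of two doubling solutions is comparable to a constant on $Q_1$.

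Suppose that $0\leq S\leq V$ on $Q_4$. One of $S$ and $V-S$ carries half of $m(3)$. By \eqref{eq:low}, this one is at least $V/K$ on $Q_1$. So the oscillation of a real ratio decreases by a fixed factor from $Q_4$ to $Q_1$. Iteration gives the second inequality, and the last assertion follows. Finally, $V$ is comparable to $[V]_1V^1$ on $Q_1$, and $\|V^1\|_1\leq K$ by (c). This gives the third inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{th:liouville}}

Write $z=s+i\eta$, with $s\in[y_-/2,y_+]$ and $\eta\geq0$. We use the previous subsection with $a=s\ell$, so that $V^r$ depends on $s$. For a small $\kappa$, define
$$\Lambda(z)=\sup_{r>0}\ \min_{c\in\mathbb C}\frac{\|cS_z-V^r\|_{\kappa r}}{\|V^r\|_{\kappa r}} .$$
The minimum is the sine of the angle between $S_z$ and $V^r$ in $\LL^2(Q_{\kappa r})$. Off $I$, the map $z\mapsto S_z$ is continuous in the uniform norm, and $|S_z|$ is bounded from below locally uniformly in $z$. By (c) and scaling, $V^r$ is Lipschitz in $s$ for the norm $\|\cdot\|_{\kappa r}$, uniformly in $r$. By doubling, $\|V^r\|_{\kappa r}$ is bounded from below. Hence $\Lambda$ is continuous off $I$.

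We claim that there is $\Lambda_0>0$, independent of $\kappa$, such that
\begin{equation}\label{eq:improve}
\Lambda(z)\leq\Lambda_0\ \text{ and }\ \eta\leq\Lambda_0\quad\Longrightarrow\quad\Lambda(z)\leq K\kappa^\alpha+K_\kappa\eta .
\end{equation}
Let $R>0$ and $r=4R/\kappa$, and let $c$ be optimal at scale $r$. Then $\|cS_z\|_{4R}\leq\|V^r\|_{4R}$. Apply (c), after scaling, with $f=i\eta\ell cS_z\mathbf 1_{Q_{4R}}$. In view of \eqref{eq:Sz}, we obtain a solution $S$ in $Q_{4R}$, for the real coefficient $s\ell$, such that
$$\|cS_z-S\|_{4R}\leq K\eta\|V^r\|_{4R}.$$
By \eqref{eq:ratio} applied to $S-V^r$, we have $|S/V^r-1|\leq K(\Lambda(z)+\eta)$ on $Q_R$. Choose $\Lambda_0$ so that this is at most $1/2$. By Lemma~\ref{lem:ratio}, both $S/V^r$ and $V^r/V^R$ are then of the form $c'(1+O(\kappa^\alpha))$ on $Q_{\kappa R}$, with $c'\neq0$. Moreover, $\|cS_z-S\|_{\kappa R}\leq K_\kappa\eta\|V^r\|_{\kappa R}\leq 2K_\kappa\eta\|S\|_{\kappa R}$ by doubling. The sine of the angle between $S_z$ and $V^R$ on $Q_{\kappa R}$ is thus at most $K\kappa^\alpha+K_\kappa\eta$. This proves \eqref{eq:improve}.

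For $z=y_-/2$, the solution $S_z$ takes its values in $[1,2]$, so it is doubling. Thus $\Lambda(y_-/2)\leq K\kappa^\alpha$ by Lemma~\ref{lem:ratio}. Take $\kappa$ small, and then $\eta_\kappa\leq\Lambda_0$ small, so that the bound in \eqref{eq:improve} is at most $\Lambda_0/2$ for $\eta\leq\eta_\kappa$. The set
$$\{y_-/2\}\cup\{s+i\eta:\ y_-/2\leq s\leq y_+,\ 0<\eta\leq\eta_\kappa\}$$
is connected, and on it $\Lambda$ takes no value in $(\Lambda_0/2,\Lambda_0]$. Therefore $\Lambda(z)\leq K\kappa^\alpha+K_\kappa\eta$ on this whole set.

Fix $R'<R$ and take $r=R/\kappa$. By doubling, the averages of $cS_z$ on $Q_R$ and on $Q_{R'}$ equal those of $V^r$, up to a relative error $K_{R/R'}\Lambda(z)$. Let $\eta\to0$ and then $\kappa\to0$. We find that
$$\arg[S_z]_R-\arg[S_z]_{R'}\longrightarrow0\quad\text{as }\eta\to0,\text{ for each }s\in I .$$
For real $s\notin I$ the same limit is obvious. Both averages map the upper half-plane into itself, so the difference of their arguments is a bounded harmonic function there. Its boundary values vanish, hence it is zero. The ratio $[S_z]_R/[S_z]_{R'}$ is therefore constant, and it equals $1$ at $z=0$. By Stieltjes inversion, $[\mu]_R=[\mu]_{R'}$.

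Letting $R'\to0$ gives $\mu(0,0)=[\mu]_R$ for every $R$. The same holds with any other point as the origin. The averages of $\mu$ on two cylinders of radius $R$ with fixed tops differ by $O(1/R)$. Hence $\mu$ is constant. \qed

\section{A regularized dynamics and its limit}\label{sec:reg}

The aim of this section is to prove Theorem~\ref{th:limit}, together with the estimates on the limit which the particle approximation requires.

\subsection{Small oscillation implies regularity}

Let $K_0=\sup|(\partial_{xx}+\partial_x)(\Sigma\rho_0)|/\rho_0$ and $A=2e^{K_0T}$. Suppose that $p$ is given by Lemma~\ref{lem:density} on $[0,t]$, and that $\ell=\Theta[p]$. For negative times $\Phi[p]$ is explicit, and $|\partial_x\Phi[p]|\leq K\rho_0$. Taking $G=-\partial_x\Phi[p]$ and $H=0$ there, we have on $(-\infty,t]\times\R$
\begin{equation}\label{eq:NL}
\partial_tp=\partial_{xx}\Phi[p]+\partial_xG+H,\qquad|G|+|H|\leq K\rho .
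\end{equation}
We consider the following conditions on $(-\infty,t]\times\R$:
\begin{gather}
A^{-1}\leq\rho/\rho_0\leq A,\label{eq:B1}\\
|(p/\rho_0)(P)-(p/\rho_0)(P')|\leq\omega\quad\text{whenever }d(P,P')\leq4r.\label{eq:B2}
\end{gather}

\begin{lem}\label{lem:reg}
For each $q>3$ there are $\omega_q>0$ and $K$ such that the following holds. If \eqref{eq:B1} and \eqref{eq:B2} hold with $r\leq\omega=\omega_q$, and if $\Psi$ has range at most $\omega r$, then for all $P=(s,x)$ and $P'$ in $(-\infty,t]\times\R$ with $d(P,P')\leq r$,
$$\|\partial_xp\|_{\LL^q(Q_r(P))}\leq Kr^{3/q-1}\rho_0(x),\qquad|p(P)-p(P')|\leq K\big(d(P,P')/r\big)^{1-3/q}\rho_0(x).$$
\end{lem}
\begin{proof}
For $|h|\leq r$, apply Lemma~\ref{lem:local} with $\mu=p$, $\mu'=p(\cdot,\cdot+h)$ and $\pi=p(P)$. The differences of $p$, $G$ and $H$ are $x$-derivatives of functions bounded by $K|h|\rho_0$. The dependence of $\Phi$ on $x$ contributes $K|h|\rho_0$ to $f_2$. Let $M=\sup_P\|\mu'-\mu\|_{\LL^q(Q_r(P))}/\rho_0(x)$, which is finite. Each $Q_{3r}$ is covered by a bounded number of cylinders $Q_r$, so that
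$$M\leq K\omega M+K|h|r^{3/q-1}.$$
For small $\omega$ this gives the first bound. By \eqref{eq:NL}, $\partial_tp=\partial_xF+H$, with $F$ satisfying the same bound as $\partial_xp$. The parabolic Poincar\'e inequality and Campanato's criterion, applied to $\la p,\varphi\ra$ for unit vectors $\varphi\in H^3(I)$, give the second bound.
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop:exist}
For each $\theta\in[0,1]$ there is a regular solution, which has the time marginals of \eqref{eq:LV} and satisfies \eqref{eq:B1}. Uniformly in $\theta$, the functions $p/\rho_0$ and $\ell$ are H\"older continuous with every exponent less than $1$, and $\partial_x\ell$ is bounded in $\LL^q((0,T)\times(j,j+1))$ for every finite $q$, uniformly in $j$.
\end{prop}
\begin{proof}
\emph{Step 1: the regularized dynamics.} Let $\Psi$ be a smooth kernel, obtained by scaling a fixed one, with support in $[\varepsilon^2,2\varepsilon^2]\times[-\varepsilon,\varepsilon]$. We solve \eqref{eq:SDE} with $\ell=\Theta[p]$ step by step. If $p$ is known up to time $t$ and satisfies \eqref{eq:B1}, then $\ell$ is known and Lipschitz up to time $t+\varepsilon^2$, so that $X$ and $p$ extend to that time.

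Take $q=8$, $\omega=\omega_8$, $r\leq\omega$ and $\varepsilon\leq\omega r$. Let $t_*\leq T$ be the largest time up to which \eqref{eq:B1} and \eqref{eq:B2} hold. Lemma~\ref{lem:reg} applies up to $t_*$. If $t_*<T$, the uniform continuity in Lemma~\ref{lem:density} shows that one of the bounds \eqref{eq:B1}, \eqref{eq:B2} is saturated on $(-\infty,t_*]\times\R$, as a supremum or an infimum.

\emph{Step 2: for fixed $r$ and small $\varepsilon$, \eqref{eq:B1} is not saturated.} Otherwise there are $\varepsilon_n\to0$, thresholds $\theta_n$ and points $(t_n,x_n)$ at which $\rho/\rho_0$ tends to $A$ or $A^{-1}$. We have $\partial_t\rho=(\partial_{xx}+\partial_x)\la\Phi[p],1\ra$ for $t>0$. By Lemma~\ref{lem:reg}, $\la\Phi[p],1\ra=\Sigma\rho+o(1)\rho_0$ uniformly. Translate by $x_n$ in space, divide by $\rho_0(x_n)$, and extract locally uniform limits $\bar\rho,\bar\rho_0,\bar\Sigma$. Then $\bar\rho$ has at most exponential growth and solves $\partial_t\bar\rho=(\partial_{xx}+\partial_x)(\bar\Sigma\bar\rho)$, with initial value $\bar\rho_0$. The maximum principle gives $e^{-K_0T}\leq\bar\rho/\bar\rho_0\leq e^{K_0T}$. This contradicts the choice of $A$.

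\emph{Step 3: there is $r$ such that $t_*=T$ for all small $\varepsilon$ and all $\theta$.} Otherwise, by Step 2, there are $r_n\to0$, $\varepsilon_n=o(r_n)$ and $\theta_n$ for which \eqref{eq:B2} is saturated. Choose two points at distance at most $4r_n$ where $p/\rho_0$ differs by at least $\omega/2$, and let $(t_n,x_n)$ be the later one. Set
$$p_n(t,x)=p(t_n+r_n^2t,\,x_n+r_nx)/\rho_0(x_n),\qquad t\leq0 .$$
By Lemma~\ref{lem:reg}, a subsequence converges locally uniformly to a nonconstant H\"older continuous function $\bar p$, with mass between $A^{-1}$ and $A$. We may assume that $\Sigma(t_n,x_n)\to\Sigma_0$ and $v(x_n,\cdot)\to v_0$. The terms $G$ and $H$ in \eqref{eq:NL} disappear in the limit, so that
$$\partial_t\bar p=\partial_{xx}(\bar\ell v_0\bar p),\qquad\bar\ell=\Sigma_0\la\bar p,1\ra/\la\bar p,v_0\ra .$$
The mass $\la\bar p,1\ra$ is a bounded ancient solution of the heat equation, hence a constant. Theorem~\ref{th:liouville} applies to the normalized image of $\bar p$ by $v_0$, and shows that $\bar\ell$ is constant. Then $\bar p(t)=g_{\bar\ell v_0s}*\bar p(t-s)$ for every $s>0$, where $g$ is the heat kernel. Letting $s\to\infty$ shows that $\bar p$ is constant, a contradiction.

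\emph{Step 4: the limit $\varepsilon\to0$.} Along a subsequence, $p$ and $\ell$ converge locally uniformly. The derivatives $\partial_x\ell$ are bounded in $\LL^8$ on unit strips, and the densities are at most $A\rho_0$. By Lemma~\ref{lem:path} with $q=2$, the processes form a Cauchy sequence. The limit is a regular solution. Its density $\rho$ solves the Fokker--Planck equation of \eqref{eq:LV}, which identifies the marginals. Since $p/\rho_0$ is H\"older continuous uniformly in $\theta$, Lemma~\ref{lem:reg} now applies for every $q$, with the Dirac kernel and with $r$ small depending on $q$. This gives the remaining assertions.
\end{proof}

\subsection{Stability and uniqueness}

We first sum the local estimates. The resulting deterministic lemma will also be used for the particles.

\begin{lem}\label{lem:global}
Let $q\geq2$ and $C>0$. Let $p$ be given by Proposition~\ref{prop:exist}, and let $w$ be $\rho_0$ or $\rho_0+\theta$. For all small enough $\omega$ there are $r\in(0,\omega]$ and $K$, independent of $\theta$, with the following property. Let $t\leq T$, and let $\Psi$ have range at most $\omega r$. Let $u$ and $R\geq0$ vanish for negative times, with $\|u\|_{w,t}<\infty$. Call a point $P$ of the lattice $(t-r^2\mathbb N)\times r\mathbb Z$ good if, in $Q_{3r}(P)$,
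\begin{gather*}
|u|\leq\omega w,\qquad u=\partial_xU_1+U_0,\qquad\partial_tu=\partial_{xx}(\Phi[p+u]-\Phi[p]+f_2)+\partial_xf_1+f_0,\\
|U_0|+|U_1|+|f_2|+|f_0|\leq R,\qquad|f_1|\leq R+C\,\Psi*|u|,
\end{gather*}
and bad otherwise. Then
$$\|u\|^q_{w,t}\leq K\|R\|^q_{w,t}+K\sum_{P\ \mathrm{bad}}\|u\mathbf 1_{Q_r(P)}\|_{w,t}^q .$$
\end{lem}
\begin{proof}
Choose $r\leq\omega$ so that $p/\rho_0$ oscillates by at most $\omega$ on cylinders of radius $3r$. On those which meet $\{\chi_\theta>0\}$ we have $w\leq K\rho$. Lemma~\ref{lem:local} therefore applies at every good point and gives
$$\|u\|_{Q_r}\leq K\omega\|u\|_{Q_{3r}}+Kr^{-1}\|R\|_{Q_{3r}},$$
with $K$ independent of $\omega$ and $r$. Raise this to the power $q$, multiply by $w(P)^{1-q}$, and sum. The cylinders $Q_{3r}$ have bounded overlap, so the first term on the right is absorbed when $\omega$ is small.
\end{proof}

\begin{prop}\label{prop:stab}
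The regular solution is unique, and the estimate of Theorem~\ref{th:limit} holds.
\end{prop}
\begin{proof}
Let $(X,\ell)$ be given by Proposition~\ref{prop:exist}, and let $(X',\ell')$ be a regular solution, with density $p'$. We treat two cases together. In the first, the thresholds are equal and we set $\mathcal E=0$. In the second, $X$ has threshold $0$, $X'$ is the solution of Proposition~\ref{prop:exist} with threshold $\theta$, and $\mathcal E=\sqrt\theta$. Constants may depend on the bound and on the modulus of continuity of $p'/\rho_0$, which are uniform in the second case.

Use Lemma~\ref{lem:global} with $q=2$, $w=\rho_0$, the Dirac kernel and $u=p'-p$. Let $D$ be given by Lemma~\ref{lem:weak} at each time, and take
$$R=K\big(D+c\,\rho\,\E[|\Delta_s|\,|\,X_s=x]\big).$$
With the notation of Lemma~\ref{lem:path} and $\tau=T$, we have $\|R\|^2_{w,t}\leq K\NN(t)$.

Suppose that the two functions $v$ agree on $Q_{3r}(P)$ and that $|u|\leq\omega\rho_0$ there. Then $\rho_0|\ell'-\ell|\leq K|u|$ on this cylinder. By \eqref{eq:FP}, \eqref{eq:split} and Lemma~\ref{lem:weak}, the point $P$ is good. So a bad point $P=(s,x)$ has $s>0$ and is of one of two kinds.
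\begin{itemize}
\item The functions $v$ differ somewhere on $Q_{3r}(P)$. Then $\rho_0(x)\leq K\theta$. By \eqref{eq:tail}, the sum of $\rho_0(x)$ over these points is at most $K\mathcal E$.
\item We have $|u|>\omega\rho_0$ at some point of $Q_{3r}(P)$. By uniform continuity, $u$ stays close to this value on a cylinder of fixed size with this point as its top. Testing $u=\partial_xU_1+U_0$ against a bump function there gives $\rho_0(x)\leq K\|R\mathbf 1_{Q_{4r}(P)}\|^2_{w,t}$.
\end{itemize}
Since $u/\rho_0$, $\ell$ and $\ell'$ are bounded, Lemma~\ref{lem:global} yields
$$\|u\|^2_{w,t}+\int_0^t\!\!\int_\R\Big(|\ell'-\ell|^2+\sup_y|a'-a|^2\Big)\rho_0\leq K(\mathcal E+\NN(t)).$$
The density of $X'$ is at most $K\rho_0$. Lemma~\ref{lem:path} then gives $\NN(T)+\E\sup_t|\Delta_t|^2\leq K\mathcal E$, which proves both assertions.
\end{proof}

\section{The interacting particle system}\label{sec:particles}

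In this section we prove Theorem~\ref{th:main}. We compare the particles with the independent processes $\bar X^n=X^{\theta,n}$. To this end we mollify both empirical measures at a scale smaller than the bandwidth, and apply Lemma~\ref{lem:global} to each realization. We write $\ell,a,p$ for the objects associated with $X^\theta$. The kernel $\Psi$ is now the convolution in $x$ by $\psi_\varepsilon$. We may assume that $N$ is large.

Fix $\nu'\in(\nu,1)$, and set
$$\delta_1=\delta^{\nu'},\qquad\eta=\varepsilon\delta,\qquad w=\rho_0+\theta .$$
Then $N\eta^3\theta\geq\delta^{-2}$. In particular $\eta,\theta\geq1/N$, and also $\delta\geq N^{-1/5}$. Consider the $\HH$-valued measures
$$\mu_t=\frac1N\sum_n\delta_{Y^n_t}\,\delta_{X^n_t},\qquad\bar\mu_t=\frac1N\sum_n\delta_{Y^n_t}\,\delta_{\bar X^n_t}.$$
It\^o's formula gives $\psi_\eta*(\mu-\bar\mu)=u+M$. Here $M(\cdot,x)$ is a continuous martingale, $u(0)=M(0)=0$, and, with $a^N=\ell^Nv$,
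\begin{equation}\label{eq:u}
\partial_tu=\partial_{xx}\psi_\eta*(a^N\mu-a\bar\mu)+\partial_x\psi_\eta*(G^N-\bar G^N)+\psi_\eta*(H^N-\bar H^N).
\end{equation}
The last four quantities are defined as in \eqref{eq:FP}, with the average over $n$ in place of the expectation. We extend $u$ by zero to negative times. The coefficients being bounded, we have the deterministic bounds
\begin{equation}\label{eq:crude}
|\partial_tu|+|\partial_xu|\leq KN^4,\qquad\int_\R(|u|+|M|)\,\dx x\leq KN^2 .
\end{equation}
Set $Z=|M|+|\psi_\eta*\bar\mu-p|$, so that $|\psi_\eta*\mu-p-u|\leq Z$, and define
$$\tau=T\wedge\inf\Big\{t\geq0:\ \sup_x\frac{|u(t,x)|}{w(x)}\geq\delta^\nu\ \text{ or }\ \sup_x\frac{Z(t,x)}{w(x)}\geq\delta_1\Big\}.$$
Before $\tau$, both $|\psi_\eta*\mu|$ and $|\psi_\eta*\bar\mu|$ are at most $Kw$. Since $\psi(0)>0$, it follows that, for both systems,
\begin{equation}\label{eq:count}
\text{at most }KN\eta\,w(x)\text{ particles lie in }[x-\eta,x+\eta],\text{ for every }x .
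\end{equation}

\subsection{The statistical error}

\begin{lem}\label{lem:noise}
With probability at least $1-K/N$, we have $Z\leq\delta_1w/2$ on $[0,\tau]\times\R$.
\end{lem}
\begin{proof}
By \eqref{eq:count}, the quadratic variation of $M(\cdot\wedge\tau,x)$ is at most $Kw(x)/(N\eta^3)\leq K\delta^2w(x)^2$. The quantity $\psi_\eta*\bar\mu-\psi_\eta*p$ is an average of independent centered variables, bounded by $K/\eta$ and with variance at most $Kw/\eta$. The Burkholder--Davis--Gundy and Rosenthal inequalities give, for each $k\geq2$ and each $(t,x)$,
$$\E\Big[\big(|M(t\wedge\tau,x)|+|\psi_\eta*(\bar\mu-p)(t,x)|\big)^k\Big]\leq K_k\,(\delta w(x))^k .$$
Recall that $\delta/\delta_1\leq N^{-\gamma(1-\nu')}$, and take $k$ large. With probability at least $1-K/N$, both quantities are then at most $\delta_1w/10$ at all points of any given grid whose cardinality is polynomial in $N$.

With probability at least $1-K/N$, all the paths $X^n,\bar X^n,Y^n$ stay in $[-N^2,N^2]$ and have increments bounded by $N|t-s|^{1/3}$. On this event, and by \eqref{eq:crude}, both quantities are H\"older continuous with a constant polynomial in $N$. A fine enough grid thus controls them on $\{|x|\leq2N^2\}$. Outside this set, $Z=|p|\leq KN^{-2}\leq\delta_1w/2$ by \eqref{eq:tail}. Finally, the bias satisfies $|\psi_\eta*p-p|\leq K\eta^{\nu'}\rho_0\leq K\delta_1^2w$ by Proposition~\ref{prop:exist}.
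\end{proof}

\subsection{Propagation of chaos}

\begin{lem}\label{lem:chaos}
For $t<\tau$ we have
\begin{equation}\label{eq:e}
|\ell^N-\ell|\leq K\big(\Psi*|u|/w+\delta_1\big).
\end{equation}
Moreover, for each $q\geq2$ and for $N$ large, $\E\|u\|^q_{w,\tau}\leq KN^3\delta_1^q$.
\end{lem}
\begin{proof}
Let $t<\tau$. By \eqref{eq:count}, $|\partial_x\psi_\varepsilon*\mu|\leq Kw/\varepsilon$. Since $\eta/\varepsilon=\delta$,
$$\psi_\varepsilon*\mu=\psi_\varepsilon*\psi_\eta*\mu+O(\delta w)=\Psi*(p+u)+O(\delta_1w).$$
Within distance $1$ of the support of $\chi_\theta$ we have $w\leq K\rho$, so that the mass of $\psi_\varepsilon*\mu$ is at least $w/K$ there. Outside this support, $\ell^N=\ell=\Sigma$. Hence, everywhere,
$$\ell^N=\Theta[p+u]+O(\delta_1),\qquad|\partial_x\ell^N|\leq K/\varepsilon,\qquad\ell=\Theta[p]+O(\delta_1).$$
The last relation uses the H\"older continuity of $p/\rho_0$ with exponent $\nu'$. This proves \eqref{eq:e}. It also shows that $a^N$ and $a$ vary by at most $K\delta_1$ over a distance $\eta$ in $x$. Therefore
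$$\psi_\eta*(a^N\mu-a\bar\mu)=\Phi[p+u]-\Phi[p]+f,\qquad|f|\leq K\delta_1w,\qquad\int_\R|f|\leq KN^2 .$$

We now treat the other terms of \eqref{eq:u}, for a fixed realization. Let $\mathbf n$ be uniform on $\{1,\dots,N\}$, and let $\zeta$ be independent with density $\psi$. Averaging over $n$ and convolving with $\psi_\eta$ amounts to taking the expectation for the pair
$$(\bar X^{\mathbf n}_t+\eta\zeta,\ X^{\mathbf n}_t+\eta\zeta).$$
Both variables have densities at most $Kw$, and their difference is $\Delta^{\mathbf n}_t=X_t^{\mathbf n}-\bar X_t^{\mathbf n}$. Let $D$ be given by Lemma~\ref{lem:weak} for this pair. It controls $u+M$, the term in $H$, and the middle term of \eqref{eq:split}. By \eqref{eq:e}, the first term of \eqref{eq:split} contributes at most $K\Psi*|u|+K\delta_1|\psi_\eta*\mu|$. The last one contributes at most $KD'$, where
$$D'(t,x)=\frac1N\sum_nc(t,\bar X_t^n)|\Delta^n_t|\,\psi_\eta(x-\bar X^n_t).$$
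Thus, for $N$ large, every lattice point before $\tau$ is good in the sense of Lemma~\ref{lem:global}, with
$$R=K\big(|f|+|M|+\delta_1|\psi_\eta*\mu|+D+D'\big).$$
The first three terms are at most $K\delta_1w$ and have integrals at most $KN^2$. For $D'$ we use Jensen's inequality and $|\psi_\eta*\bar\mu|\leq Kw$. We obtain
$$\|R(t)\|_w^q\leq KN^3\delta_1^q+\frac KN\sum_nc(t,\bar X^n_t)^q|\Delta^n_t|^q .$$
Let $\NN$ be as in Lemma~\ref{lem:path} for the pair $(\bar X^n,X^n)$. By exchangeability it does not depend on $n$. Lemma~\ref{lem:global}, applied up to time $t\wedge\tau$, gives
\begin{equation}\label{eq:uN}
\E\|u\|^q_{w,t\wedge\tau}\leq K\big(N^3\delta_1^q+\NN(t)\big).
\end{equation}

On the other hand, for $s<\tau$,
$$\frac1N\sum_n|\ell^N-\ell|^q(s,X^n_s)\leq K\delta_1^q+K\int_\R|\ell^N-\ell|^q\la\psi_\eta*\mu,1\ra\,\dx x\leq K\delta_1^q+K\|u(s)\|^q_w .$$
By exchangeability and \eqref{eq:uN}, the assumption of Lemma~\ref{lem:path} holds with $\mathcal E=N^3\delta_1^q$. Hence $\NN(T)\leq KN^3\delta_1^q$, and \eqref{eq:uN} completes the proof.
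\end{proof}

The factor $N^3$ is harmless, because $q$ is arbitrary.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $\tau<T$ and that the event of Lemma~\ref{lem:noise} occurs. Then $|u(\tau,x)|\geq\delta^\nu w(x)$ for some $x$, and $\delta^\nu w\geq N^{-2}$. By \eqref{eq:crude}, $|u|\geq\delta^\nu w/4$ at all earlier points within Euclidean distance $N^{-6}/K$ of $(\tau,x)$. These points have positive times, since $u$ vanishes for $t\leq0$. Therefore $\|u\|^q_{w,\tau}\geq(\delta^\nu/K)^qN^{-13}$. By Markov's inequality and Lemma~\ref{lem:chaos},
$$\PP(\tau<T)\leq\frac KN+KN^{16}\delta^{(\nu'-\nu)q}\leq\frac KN,$$
if $q$ is chosen so that $\gamma(\nu'-\nu)q\geq17$.

On $\{\tau=T\}$, \eqref{eq:e} gives $\sup|\ell^N-\ell|\leq K\delta^\nu$. On the complement this supremum is bounded, and $1/N\leq\delta^2$. This proves the first bound in \eqref{eq:main1}. The second follows from Lemma~\ref{lem:path}, with $q=2$, the stopping time $T$, and $\mathcal E=\delta^{2\nu}$. Finally, \eqref{eq:main2} follows from \eqref{eq:main1} and Theorem~\ref{th:limit}.
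\end{proof}

\subsection{Choice of the parameters and limitations}

For $\varepsilon=N^{-b}$ with $0<b<1/3$, any threshold $\theta=N^{-b'}$ with $0<b'<1-3b$ gives a polynomial rate. With the usual bandwidth $\varepsilon=N^{-1/5}$ and with $\theta=N^{-1/6}$, the right-hand side of \eqref{eq:main2} is $O(N^{-1/12})$ once $\nu\geq9/10$. We do not expect these exponents to be optimal. The constants may grow with $T$ and with $y_+/y_-$.

A deterministic initial price is not covered by Assumption~\ref{hyp:0}. One can start from a logistic law of width $s$ around it, which moves the marginals of \eqref{eq:LV} by $O(s)$ in Wasserstein distance. If $s$ tends to $0$ slowly enough with $N$, Theorem~\ref{th:main} shows that the marginals of the particles converge to the market ones. This argument gives neither a rate nor the limit on path space. We have also not treated unbounded or rough variance factors, or the discretization in time.

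\begin{thebibliography}{99}

\bibitem{AT} F.~Abergel and R.~Tachet. A nonlinear partial integro-differential equation from mathematical finance. {\em Discrete Contin. Dyn. Syst.}, 27, 2010.

\bibitem{Ar} M.~Arnese. Regularity and propagation of chaos for conditional McKean--Vlasov equations. arXiv:2507.22222, 2025.

\bibitem{Ba} P.~Bauman. Positive solutions of elliptic equations in nondivergence form and their adjoints. {\em Ark. Mat.}, 22, 1984.

\bibitem{BBBS} C.~Bayer, D.~Belomestny, O.~Butkovsky, and J.~Schoenmakers. A reproducing kernel Hilbert space approach to singular local stochastic volatility McKean--Vlasov models. {\em Finance Stoch.}, 28, 2024.

\bibitem{BBHS} C.~Bayer, D.~Belomestny, P.~P.~Hager, and J.~Schoenmakers. Local stochastic volatility iterations. arXiv:2611.18214, 2026.

\bibitem{CDL} G.~Crippa and C.~De~Lellis. Estimates and regularity results for the DiPerna--Lions flow. {\em J. Reine Angew. Math.}, 616, 2008.

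\bibitem{Dj} M.~F.~Djete. Non-regular McKean--Vlasov equations and calibration problem in local stochastic volatility models. arXiv:2208.09986, 2022.

\bibitem{Es} L.~Escauriaza. Bounds for the fundamental solutions of elliptic and parabolic equations in nondivergence form. {\em Comm. Partial Differential Equations}, 25, 2000.

\bibitem{FS} E.~B.~Fabes and M.~V.~Safonov. Behavior near the boundary of positive solutions of second order parabolic equations. {\em J. Fourier Anal. Appl.}, 3, 1997.

\bibitem{FJWZ} P.~K.~Friz, B.~Jourdain, T.~Wagenhofer, and A.~Zhou. On the weak error for local stochastic volatility models. Preprint, 2025.

\bibitem{GHL} J.~Guyon and P.~Henry-Labord\`ere. Being particular about calibration. {\em Risk}, 25, 2012.

\bibitem{Gy} I.~Gy\"ongy. Mimicking the one-dimensional marginal distributions of processes having an It\^o differential. {\em Probab. Theory Relat. Fields}, 71, 1986.

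\bibitem{JLR} B.~Jourdain, T.~Leli\`evre, and R.~Roux. Existence, uniqueness and convergence of a particle approximation for the Adaptive Biasing Force process. {\em ESAIM: M2AN}, 44, 2010.

\bibitem{JZ} B.~Jourdain and A.~Zhou. Existence of a calibrated regime switching local volatility model. {\em Math. Finance}, 30, 2020.

\bibitem{Kr} N.~V.~Krylov. {\em Controlled Diffusion Processes}. Springer, 1980.

\bibitem{KS} N.~V.~Krylov and M.~V.~Safonov. A certain property of solutions of parabolic equations with measurable coefficients. {\em Math. USSR Izv.}, 16, 1981.

\bibitem{LSZ} D.~Lacker, M.~Shkolnikov, and J.~Zhang. Inverting the Markovian projection, with an application to local stochastic volatility models. {\em Ann. Probab.}, 48, 2020.

\bibitem{Li} G.~M.~Lieberman. {\em Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{Mu} S.~Mustapha. Strong existence and uniqueness of a calibrated local stochastic volatility model. arXiv:2406.14074, 2024.

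\bibitem{RT} C.~Reisinger and M.~O.~Tsianni. Numerical analysis of a particle system for the calibrated Heston-type local stochastic volatility model. arXiv:2504.14343, 2025.

\bibitem{RAA} H.-K.~Rhee, R.~Aris, and N.~R.~Amundson. On the theory of multicomponent chromatography. {\em Philos. Trans. Roy. Soc. London A}, 267, 1970.

\bibitem{Ru} D.~Ruelle. Analycity properties of the characteristic exponents of random matrix products. {\em Adv. Math.}, 32, 1979.

\bibitem{St} E.~M.~Stein. {\em Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\end{thebibliography}

\end{document}
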